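\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cells}{\mathcal{C}}
\newcommand{\pth}[1]{\left(#1\right)}
\newcommand{\defn}[1]{\emph{#1}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\slp}{sl}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\title{The number of planar chirotopes and the bias of independent sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the number of chirotopes of $n$ points in general position in the plane lies between $(2/e^3-o(1))^n n^{4n}$ and $(1/8+o(1))^n n^{4n}$. These bounds differ by a factor of about $1.26^n$, against more than $1400^n$ for the classical ones. We use them to prove two conjectures of Goaoc and Welzl. First, for every probability measure on the plane that vanishes on lines, the order type of $n$ independent points falls with high probability in an exponentially small fraction of the simple order types. Second, the simple order types form an exponentially small fraction of all realizable order types.
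\end{abstract}

\maketitle

\section{Introduction}

A \defn{point configuration} of size $n$ is a sequence $P=(p_1,\dots,p_n)$ of points of $\R^2$. Its \defn{chirotope} is the function on triples of labels given by
\[ \chi_P(u,v,w) := \sign\det\begin{pmatrix} p_u&p_v&p_w\\ 1&1&1\end{pmatrix}. \]
We call $P$ and $\chi_P$ \defn{generic} (or \defn{simple}) if no three of the points are aligned. An \defn{order type} is a chirotope up to relabeling. All chirotopes in this paper are realizable, that is, they come from point configurations. We write $g_n$ for the number of generic chirotopes of size $n$, and $a_n$ for the number of all chirotopes of size $n$.

Goodman and Pollack~\cite{GP} and Alon~\cite{Alon} determined $g_n$ up to an exponential factor in 1986. Inserting the points one at a time gives a lower bound, and Warren's theorem~\cite{Warren} gives an upper bound:
\[ \pth{\frac1{8e^4}-o(1)}^n n^{4n}\le g_n\le \pth{\frac{4e^2}9+o(1)}^n n^{4n}. \]
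The two constants are about $0.0023$ and $3.28$. Our first result replaces them by about $0.0996$ and $0.125$.

\begin{theorem}\label{t:count}
As $n\to\infty$,
\[ \pth{\frac2{e^3}-o(1)}^n n^{4n}\le g_n\le\pth{\frac18+o(1)}^n n^{4n}. \]
\end{theorem}

The obvious way to produce a random chirotope is to draw $n$ independent points from a Borel probability measure $\mu$ on $\R^2$. The result is almost surely generic if $\mu$ is \defn{line-free}, meaning that every line has measure zero. Goaoc and Welzl~\cite[\S1.4]{GW} conjectured that this method reaches only a vanishing fraction of the generic chirotopes, however $\mu$ is chosen. We prove this conjecture. The fraction is exponentially small, and $\mu$ may even depend on $n$.

\begin{theorem}\label{t:conc}
For every $\varepsilon>0$ there is an $n_0$ with the following property. For every $n\ge n_0$ and every line-free probability measure $\mu$ on $\R^2$, there is a set of at most $0.998^n g_n$ generic chirotopes that contains the chirotope of $n$ independent points of law $\mu$ with probability at least $1-\varepsilon$. The same holds for order types, with $g_n$ replaced by the number of generic order types of size $n$.
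\end{theorem}

Goaoc and Welzl~\cite[\S1.1]{GW} also conjectured that the generic order types make up a small, and probably vanishing, proportion of all order types. This too is true.

\begin{theorem}\label{t:all}
As $n\to\infty$,
\[ \pth{\frac8{e^3}-o(1)}^n n^{4n}\le a_n\le\pth{\frac12+o(1)}^n n^{4n}. \]
For large $n$, the generic chirotopes form a fraction at most $0.32^n$ of all chirotopes of size $n$, and the same holds for order types.
\end{theorem}

\noindent
Theorem~\ref{t:all} remains valid if one only allows configurations of pairwise distinct points.

\subsection{Proof overview}

For the upper bounds, we find a critical point of one fixed function in each realization space. We count these critical points with a B\'ezout bound that treats each point of the configuration as a separate group of variables (Section~\ref{s:bezout}).

\medskip

For the lower bounds, we construct all the points at once. We prescribe almost $2n$ alignments, which may depend on each other cyclically, through a combinatorial object that we call a blueprint (Section~\ref{s:blueprints}). When the ordinates of the points have very different orders of magnitude, these equations become triangular at leading order, and so they have a real solution (Section~\ref{s:realize}). We then perturb this solution and add $o(n/\log n)$ points, so that the blueprint can be read from the chirotope (Section~\ref{s:decode}). Each alignment can be kept or broken independently of the others, which accounts for the factor $4^n$ between the lower bounds of Theorems~\ref{t:count} and~\ref{t:all}.

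\medskip

For Theorem~\ref{t:conc}, we bound the probability of a chirotope from below in terms of the cell that contains each point in the arrangement of lines spanned by the others. This arrangement has about $n^4/8$ cells. We show that no measure can be spread evenly over them, because the cell of a given point is more likely than an average cell to be cut by a new line (Sections~\ref{s:cells} and~\ref{s:hazard}). It follows that independent points essentially reach at most $(\kappa+o(1))^nn^{4n}$ chirotopes (Section~\ref{s:typical}), where
\[ \kappa:=\tfrac14e^{\gamma-3/2}=0.09935\ldots \]
and $\gamma$ is Euler's constant. Since $2/e^3=0.09957\ldots$, the lower bound of Theorem~\ref{t:count} is just strong enough to conclude (Section~\ref{s:proofs}).

\subsection{Context, motivation, and related work}

\subsubsection*{Extensions of chirotopes.}
Our starting point is the work of Goaoc and Padrol~\cite{GoPa} on the extensions of a chirotope that can be realized on top of a given realization. One generic realization offers $(1/8+o(1))n^4$ generic one-point extensions, and the classical lower bound is the product of these numbers. Goaoc and Padrol conjecture that a uniformly random chirotope has on average at most $cn^4$ one-point extensions over all its realizations. In the generic setting this average is $g_{n+1}/g_n$. By Theorem~\ref{t:count}, the geometric mean of $g_{k+1}/(k^4g_k)$ over $3\le k\le n$ is asymptotically between $2e>5.43$ and $e^4/8<6.83$. So any valid constant $c$ is at least $2e$, more than $43$ times what a single realization provides. We do not prove their conjecture, which asks for a bound at every $n$. We also leave open whether $g_n^{1/n}/n^4$ converges.

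\subsubsection*{Order types of random points.}
Devillers, Duchon, Glisse and Goaoc~\cite{DDGG} conjectured concentration for uniform points in a square, and showed that counting coordinate bits at order $n\log n$ cannot prove it. Goaoc and Welzl~\cite{GW} proved concentration for Gaussian measures and for uniform measures on smooth or polygonal convex bodies. They use that such samples have many extreme points, whereas a uniformly random chirotope has about four. For arbitrary measures, a bias between order types of small size was known~\cite{Limits}. Our argument does not involve the convex hull. It compares entropies at order $n$.

\subsubsection*{Restricted classes of chirotopes.}
There are already $n^{4n+o(n)}$ chirotopes on integer grids of polynomial size~\cite{Scheucher}, and as many tropical chirotopes, by a result of Allamigeon, Chen, Gaubert and Goaoc~\cite{ACGG}. The constant $(d!)^{-(d+1)}$, which is $1/8$ for $d=2$, appears in~\cite{ACGG} in an upper bound for tropical hyperplane arrangements, proved by counting lattice points. Proposition~\ref{p:upper} obtains this constant for all generic real chirotopes in $\R^d$.

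\subsubsection*{Techniques.}
Bounding regions by the critical points of a product of polynomials is a known method~\cite{BSW,CHKS}. Coordinates of widely separated magnitudes are familiar from Viro's patchworking and from stretched grids~\cite{BMN}. Section~\ref{s:hazard} uses defining sets in the manner of Clarkson and Shor~\cite{CS}. It is guided by the Gamma laws known for cells of Poisson line processes~\cite{MZ}. Those laws do not apply here, since the lines spanned by a sample are dependent and $\mu$ is arbitrary.

\section{Terminology and preliminaries}\label{s:prelim}

We write $[n]=\{1,\dots,n\}$, and logarithms are natural. Besides the inequalities of Chernoff and Efron--Stein, we use three standard results.

\medskip

\emph{The multihomogeneous B\'ezout bound}~\cite{MS}. Consider a square system of polynomial equations whose variables are split into groups of sizes $N_0,\dots,N_n$. Suppose that the $k$th equation has degree at most $\delta_{k,i}$ in the $i$th group. Then the number of complex solutions with invertible Jacobian is at most the coefficient of $\prod_i z_i^{N_i}$ in $\prod_k\sum_i\delta_{k,i}z_i$.

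\medskip

\emph{The Mecke formula}~\cite[Chapter~4]{LP}. Let $\mu$ be line-free. We write $\Pi_\lambda$ for a Poisson process of intensity $\lambda\mu$, that is, a set of independent points of law $\mu$ whose number is Poisson with mean $\lambda$. For measurable $f\ge0$,
\[ \E\sum_{D\subseteq\Pi_\lambda,\ |D|=j}f(D,\Pi_\lambda)=\frac{\lambda^j}{j!}\int\E f(D,\Pi_\lambda\cup D)\,d\mu^j(D). \]

\emph{Subadditivity of entropy}~\cite[Chapter~4]{BLM}, applied to an indicator function. Let $P$ have law $\mu^n$, and let $A\subseteq(\R^2)^n$ have positive measure. Let $A_v(P)$ be the set of $x$ such that replacing $p_v$ by $x$ in $P$ gives an element of $A$. Then
\begin{equation}\label{eq:tensor}
\log\frac1{\mu^n(A)}\le\sum_{v=1}^n\E\Big[\log\frac1{\mu(A_v(P))}\ \Big|\ P\in A\Big].
\end{equation}

We pass from chirotopes to order types with the following known fact (see~\cite{GW}).

\begin{lemma}\label{l:sym}
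A generic order type of size $n\ge3$ has at least $(n-1)!$ distinct labelings.
\end{lemma}
\begin{proof}
A permutation that preserves the chirotope and fixes an extreme point preserves the angular order of the other points around it, so it is the identity. Hence at most $n$ permutations preserve the chirotope.
\end{proof}

\section{Upper bounds from critical points}\label{s:bezout}

In this section only, we work in $\R^d$, where chirotopes record the orientations of $(d+1)$-tuples.

\begin{lemma}\label{l:bezout}
Let $f_1,\dots,f_N$ be real polynomials on $(\R^d)^n$, each of degree at most $1$ in each point $p_v$. Suppose that each point appears in at most $\Delta$ of them. Then $U:=\{P: f_1(P)\cdots f_N(P)\ne0\}$ has at most $\pth{(\Delta+dn)^d/d!}^n$ connected components.
\end{lemma}
\begin{proof}
By Sard's theorem, the map $\Phi(P):=P-\sum_k\nabla f_k(P)/f_k(P)$ from $U$ to $\R^{dn}$ has a regular value $Q$. The function $e^{-\|P-Q\|^2/2}\prod_k|f_k(P)|$ vanishes outside $U$ and tends to $0$ at infinity. It therefore has a maximum in each component of $U$, and there $\Phi(P)=Q$. With $u_k=1/f_k(P)$, each such maximum gives a solution of
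\[ u_kf_k(P)=1\quad(k\in[N]),\qquad P-\sum_ku_k\nabla f_k(P)=Q. \]
The Jacobian of this system is invertible at that solution, because eliminating the $u_k$ leaves $D\Phi(P)$.

Take $(u_1,\dots,u_N)$ as one group of variables and each $p_v$ as another. Every equation has degree at most $1$ in every group. Setting $z_0=1$ in the B\'ezout bound, the number of components is at most the coefficient of $\prod_vz_v^d$ in
\[ \Big(1+\sum_vz_v\Big)^{dn}\prod_k\Big(1+\sum_{v:\ p_v\text{ appears in }f_k}z_v\Big). \]
This polynomial is dominated coefficientwise by $\exp\big((\Delta+dn)\sum_vz_v\big)$, which gives the bound.
\end{proof}

\begin{proposition}\label{p:upper}
For $n\ge3$ we have
\[ g_n\le\pth{\frac{(n^2+n+2)^2}8}^n\qquad\text{and}\qquad a_n\le\pth{\frac{(n^2-n+2)^2}2}^n. \]
For fixed $d\ge2$, there are at most $\big((d!)^{-(d+1)}+o(1)\big)^nn^{d^2n}$ generic chirotopes of $n$ points in $\R^d$.
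\end{proposition}
\begin{proof}
For generic chirotopes, apply Lemma~\ref{l:bezout} to the orientation determinants, with $\Delta=\binom{n-1}d$. For $a_n$, choose one realization of each chirotope, and let $\delta>0$ be smaller than the absolute value of every nonzero determinant in these realizations. Then the polynomials $\det\pm\,\delta$ take pairwise distinct sign vectors on them, with no zero entry. Apply the lemma with $\Delta=2\binom{n-1}2$.
\end{proof}

\section{Tools: Blueprints}\label{s:blueprints}

An \defn{$(m,R)$-blueprint} gives each label $v\in[m]$ a \defn{position} $(r(v),c(v))\in[R]^2$, made of a \defn{row} and a \defn{column}. We say that $v$ is \defn{below} $u$ if $r(v)<r(u)$. In addition, each label $v$ carries at most one link of each of the following two kinds.
\begin{itemize}
\item A \defn{horizontal link} is a triple $(v,v',w)$ with $r(v)=r(v')>r(w)$. Its \defn{slot} is $(r(v),c(w))$.
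\item A \defn{vertical link} is a triple $(v,v',w)$ with $c(v)=c(v')$ and $r(w)>\max(r(v),r(v'))$. Its \defn{slot} is $(r(w),c(v))$.
\end{itemize}
We call $v'$ the \defn{parent} of $v$, we call $v$ and $v'$ the \defn{ends} of the link, and we call $w$ its \defn{target}. We require that:
\begin{enumerate}[(B1)]
\item for each kind of link, the parent map has no cycle (in particular $v'\neq v$);
\item the positions of the labels and the slots of the links are pairwise distinct elements of $[R]^2$.
\end{enumerate}
A label that carries no horizontal link is a \defn{horizontal root}, and \defn{vertical roots} are defined in the same way. By (B1), the horizontal links of a row, seen as edges between their ends, form a tree once the horizontal roots of that row are merged into one vertex. We call it the \defn{tree of the row}. The vertical links define the \defn{tree of a column} similarly.

\begin{lemma}\label{l:many}
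Let $R=\lceil m^{2/3}\rceil$. There is a family of at least $(2/e^3)^mm^{4m}e^{-o(m)}$ distinct $(m,R)$-blueprints that have the same horizontal roots, the same vertical roots, and $2m-o(m)$ links.
\end{lemma}
\begin{proof}
Put $k=m/R$ and $\varepsilon=1/\log^2m$. Call an injective choice of positions \emph{balanced} if each row contains $(1\pm\varepsilon^2)k$ labels and, for every $i$, each column contains $(i/R\pm\varepsilon^2)k$ labels in its first $i$ rows. By the Chernoff bound for hypergeometric variables, a uniformly random injection is balanced with probability $1-O(R^2)e^{-\Omega(\varepsilon^4k)}$. So for large $m$ there are at least $\frac12(R^2-m)^m=R^{2m}e^{-o(m)}$ balanced injections. Fix one.

\medskip

Let $s(v)=r(v)/R$, and call $v$ \emph{active} if $\varepsilon\le s(v)\le1-\varepsilon$. All but $O(\varepsilon m)=o(m/\log m)$ labels are active. We give each active label one link of each kind, ignoring (B1) and (B2) for now. For an active label with $s(v)=s$, the numbers of possible horizontal and vertical links are, respectively,
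\[ km\big(s+O(\varepsilon^2)\big)\quad\text{and}\quad km\pth{\int_0^1\big(1-\max(s,s')\big)\,ds'+O(\varepsilon^2)}=km\pth{\frac{1-s^2}2+O(\varepsilon^2)}. \]
Both are $\Omega(\varepsilon km)$, and the relative errors are $O(\varepsilon)$. The distribution function of the values $s(v)$ is within $O(\varepsilon^2)$ of the uniform one. The function $\log\frac{s(1-s^2)}2$ has total variation $O(\log\frac1\varepsilon)$ on $[\varepsilon,1-\varepsilon]$, and
\[ \int_0^1\log\frac{s(1-s^2)}2\,ds=\log2-3. \]
There are therefore at least $(km)^{2m}(2/e^3)^me^{-o(m)}$ ways to choose all the links.

\medskip

Make this choice uniformly at random. A given link has a given parent with probability at most $q=O(1/(\varepsilon k))$. So for each kind of link, a given label lies on a cycle of a given length $j$ with probability at most $q$. The expected number of cycles is thus at most $2\sum_{j\le m}mq/j=O(m^{2/3}\log^3m)$.

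A given link has a given slot with probability at most $q'=O(k/(\varepsilon m))$. The slot of the horizontal link of $v$ lies in the row of $v$, and the slot of its vertical link lies in the column of $v$. The expected number of coincidences forbidden by (B2) is thus $O(mkq'+m^2q'^2)=O(m^{2/3}\log^4m)$.

Hence at least half of the choices become blueprints after deleting at most $m^{3/4}$ links. Each blueprint arises in this way from at most $m^{2m^{3/4}}=e^{o(m)}$ choices. Summing over the balanced injections and using $Rk=m$, we get at least $(2/e^3)^mm^{4m}e^{-o(m)}$ blueprints. Their two sets of roots have size $o(m)$ and so take $e^{o(m)}$ values. We keep the most frequent one.
\end{proof}

\section{Realizing a blueprint}\label{s:realize}

Fix reals $\xi_1,\dots,\xi_R$ that are algebraically independent over $\Q$, and put $h_i=3^i$. Note that a sum $h_i+h_{i'}$ determines the multiset $\{i,i'\}$. Given a blueprint, we abbreviate $\xi(v)=\xi_{c(v)}$ and $h(v)=h_{r(v)}$. We set $\eta_v=1$ for each horizontal root $v$, and
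\begin{equation}\label{eq:eta}
\eta_v=\eta_{v'}\,\frac{\xi(v)-\xi(w)}{\xi(v')-\xi(w)}\qquad\text{for each horizontal link }(v,v',w).
\end{equation}
By (B1) and (B2), these numbers are well defined and nonzero.

\begin{lemma}\label{l:realize}
For every blueprint and all large $t$ there is a configuration $P(t)$ of points $p_v=(x_v,y_v)$, whose coordinates are convergent Laurent series in $t^{-3}$, such that:
\begin{enumerate}[(i)]
\item $x_v\to\xi(v)$ and $y_v\sim\eta_vt^{h(v)}$ as $t\to\infty$, and $x_v=\xi(v)$ if $v$ is a vertical root;
\item the three points of each link are aligned;
\item the orientation determinants of the links have linearly independent gradients at $P(t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $y_v=t^{h(v)}\bar y_v$. We impose $x_v=\xi(v)$ for vertical roots, $\bar y_v=1$ for horizontal roots, and
\begin{align*}
x_v-x_{v'}-(x_w-x_{v'})\frac{y_v-y_{v'}}{y_w-y_{v'}}&=0&&\text{for vertical links }(v,v',w),\\
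t^{-h(v)}\big((y_v-y_w)(x_{v'}-x_w)-(y_{v'}-y_w)(x_v-x_w)\big)&=0&&\text{for horizontal links }(v,v',w).
\end{align*}
These are $2m$ equations in the $2m$ unknowns $x_v,\bar y_v$. By the conditions on the rows of a link, they are analytic in $(x,\bar y,t^{-3})$ near the point given by $x_v=\xi(v)$, $\bar y_v=\eta_v$ and $t^{-3}=0$. For $t^{-3}=0$, the two displayed equations become
\[ x_v-x_{v'}=0\qquad\text{and}\qquad\bar y_v(x_{v'}-x_w)-\bar y_{v'}(x_v-x_w)=0, \]
so that point is a solution. Order the unknowns with the $x_v$ before the $\bar y_v$, and with parents before children in each block. The Jacobian at that point is then triangular, and its diagonal entries are $1$ or $\xi(v')-\xi(w)\neq0$. The analytic implicit function theorem gives a solution for large $t$, at which the Jacobian is still invertible. The equation of each link is its determinant times a nonvanishing factor, so (ii) and (iii) follow.
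\end{proof}

We write $\slp(u,v)$ for the slope of the line $p_up_v$. In $P(t)$, each slope is identically $0$, identically infinite, or asymptotic to $\theta t^a$ with $\theta\ne0$ and $a\in3\mathbb Z$. We say that the pair $\{u,v\}$ has \defn{level $i$} if $a=h_i$. For large $t$ this is equivalent to
\begin{equation}\label{eq:level}
t^{h_i-1}<|\slp(u,v)|<t^{h_i+1}.
\end{equation}
For two distinct labels $u,v$ in the same row $i$, define
\[ F_{uv}(\xi):=\eta_v(\xi(u)-\xi)-\eta_u(\xi(v)-\xi). \]
This affine function of $\xi$ is not identically zero. The orientation determinant of $p_u$, $p_v$ and $(\xi,0)$ is $t^{h_i}(F_{uv}(\xi)+o(1))$. The next two lemmas recognize the links from this asymptotic information.

\begin{lemma}\label{l:row}
Let $u,v$ be distinct labels in row $i$, and suppose that $(i,j)$ is not the position of a label. Then $F_{uv}(\xi_j)=0$ if and only if $u$ and $v$ are the ends of a horizontal link with slot $(i,j)$.
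\end{lemma}
\begin{proof}
The equation $F_{uv}(\xi_j)=0$ says that $\eta_u/\eta_v=(\xi(u)-\xi_j)/(\xi(v)-\xi_j)$, so one direction is~\eqref{eq:eta}. For the other, follow the path from $u$ to $v$ in the tree of row $i$. It expresses $\eta_u/\eta_v$ as a product of factors $(\xi(a)-\xi_l)/(\xi(b)-\xi_l)$, one for each link on the path, where $a,b$ are the ends of the link and $(i,l)$ is its slot. By (B2), the indices $l$ are pairwise distinct and none is the column of a label of row $i$. So no two of these linear forms are proportional, and nothing cancels. By unique factorization in $\Q[\xi_1,\dots,\xi_R]$, the path consists of a single link, with $l=j$ and $\{a,b\}=\{u,v\}$.
\end{proof}

\begin{lemma}\label{l:column}
Let $u,z$ be labels in column $j$, with $z$ below $u$, and suppose that $\{u,z\}$ has level $i$. Then $u$ is the upper end of a vertical link with slot $(i,j)$, and the target $w$ of this link satisfies $\slp(u,z)\sim\slp(u,w)$.
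\end{lemma}
\begin{proof}
Let $\ell$ be a vertical link of column $j$, with upper end $u_\ell$, lower end $z_\ell$ and target $w_\ell$. By (B2) we have $c(w_\ell)\ne j$, so the slope of its line has order $t^{h(w_\ell)}$. Hence
\begin{equation}\label{eq:incr}
x_{u_\ell}-x_{z_\ell}\sim y_{u_\ell}/\slp(u_\ell,w_\ell),
\end{equation}
which has order $t^{h(u_\ell)-h(w_\ell)}$. Distinct links of column $j$ have their targets in distinct rows, so these exponents are pairwise distinct.

All vertical roots of column $j$ have the same abscissa. So $x_u-x_z$ is the signed sum of the increments~\eqref{eq:incr} along the path from $u$ to $z$ in the tree of the column. The path is nonempty since $\slp(u,z)$ is finite, and one link $\ell$ dominates the sum. As $y_u-y_z\sim y_u$, we obtain $h_i+h(u_\ell)=h(u)+h(w_\ell)$. Since $h(u_\ell)\ne h(w_\ell)$, this forces $u_\ell=u$ and $r(w_\ell)=i$. The link $\ell$ is incident to $u$, so it is the first link of the path. Thus $x_u-x_z\sim x_u-x_{z_\ell}$, and the last claim follows from~\eqref{eq:incr}.
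\end{proof}

Each of these lemmas locates only part of a link. The rest is found by comparing slopes at one end.

\begin{lemma}\label{l:pencil}
The following holds in $P(t)$ for all large $t$.
\begin{enumerate}[(a)]
\item Consider a horizontal link with ends $u,v$, target $w$ and slot $(i,j)$. Let $S$ be the set of labels of column $j$ that are below $u$. Then $\{u,z\}$ has level $i$ for every $z\in S\cup\{v\}$, and $w$ is the only $z\in S$ with $\slp(u,z)=\slp(u,v)$.
\item Consider a vertical link with upper end $u$, lower end $v$, target $w$ and slot $(i,j)$. Let $S$ be the set of labels $z$ of column $j$ below $u$ such that $\{u,z\}$ has level $i$. Then $v$ is the only $z\in S$ with $\slp(u,z)=\slp(u,w)$. Moreover, $\{u,w'\}$ has level $i$ for every $w'$ in row $i$. If $w'\neq w$, then $\slp(u,w')$ is either larger than all the slopes $\slp(u,z)$ with $z\in S$, or smaller than all of them.
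\end{enumerate}
\end{lemma}
\begin{proof}
Two Laurent series either coincide or differ for all large $t$, so we may argue with the series.

(a) For $z\in S$ we have $\slp(u,z)\sim t^{h_i}\eta_u/(\xi(u)-\xi_j)$, and $\slp(u,v)=\slp(u,w)$ with $w\in S$. If another $z\in S$ were on the line of the link, then $\{w,z\}$ would have level $i$. By Lemma~\ref{l:column}, $(i,j)$ would also be the slot of a vertical link, against (B2).

(b) For $w'$ in row $i$ we have $\slp(u,w')\sim t^{h_i}\eta_{w'}/(\xi(w')-\xi_j)$. In particular $v\in S$. If another $z\in S$ were on the line of the link, then $\{v,z\}$ would have level $i$. By Lemma~\ref{l:column}, the link with slot $(i,j)$ would then have $v$ or $z$ as its upper end, which is false.

If $w'\ne w$ gave the same leading coefficient as $w$, then $F_{ww'}(\xi_j)=0$. By Lemma~\ref{l:row}, $(i,j)$ would also be the slot of a horizontal link, against (B2). On the other hand, $\slp(u,z)\sim\slp(u,w)$ for all $z\in S$ by Lemma~\ref{l:column}. This proves the last claim.
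\end{proof}

\section{Reading a blueprint from a chirotope}\label{s:decode}

\begin{proposition}\label{p:decode}
Let $\B$ be a family of $(m,R)$-blueprints with the same horizontal roots, the same vertical roots, and $N$ links each. For every $n\ge m+12R$ we have $g_n\ge|\B|$ and $a_n\ge2^N|\B|$.
\end{proposition}
\begin{proof}
Choose $\delta>0$ so that the intervals $[\xi_j-\delta,\xi_j+\delta]$ are disjoint, and so that no function $F_{uv}$ of any blueprint in $\B$ vanishes on one of them, except possibly at its center. Then fix one $t$ that is large enough for all blueprints in $\B$. For $i,j\in[R]$ and a large $L$, consider the $12R$ \emph{markers}
\[ (\xi_j\pm\delta,0),\quad(\xi_j\pm\delta,1),\quad(0,\pm t^{h_i+1}),\quad(1,\pm t^{h_i+1}),\quad(L,\pm Lt^{h_i\pm1}). \]
In $P(t)$, each of the following signs is nonzero and is given by the orientation of a triple involving markers:
\begin{enumerate}[(T1)]
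\item the signs of $x_v-\xi_j\pm\delta$ and of $y_v\pm t^{h_i+1}$;
\item the signs of $F_{uv}(\xi_j\pm\delta)$, for distinct $u,v$ in the same row;
\item the signs of $(y_v-y_u)\pm t^{h_i\pm1}(x_v-x_u)$, for distinct $u,v$.
\end{enumerate}

\medskip

Take a blueprint in $\B$ and a subset $J$ of its links. By Lemma~\ref{l:realize}(iii), there is a configuration $P^J$, arbitrarily close to $P(t)$, such that
\begin{align*}
\slp(u,w)&\ge\slp(u,v)&&\text{for each horizontal link with ends $u<v$ and target $w$},\\
\slp(u,v)&\ge\slp(u,w)&&\text{for each vertical link with upper end $u$, lower end $v$ and target $w$},
\end{align*}
with strict inequality exactly for the links in $J$. We take $P^J$ close enough to preserve the orientations in (T1)--(T3) and all strict inequalities between finite slopes of $P(t)$. When $J$ contains all the links, these conditions are open, and we take $P^J$ generic. Finally we move the markers slightly, keeping (T1)--(T3), and we add $n-m-12R$ further points. We do this so that no marker or further point is aligned with two other points. The resulting configuration has $n$ distinct points, and it is generic when $J$ contains all the links.

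\medskip

It remains to recover the blueprint and $J$ from the chirotope of this configuration. The signs (T1) give the positions. By~\eqref{eq:level}, the signs (T3) tell which pairs $\{u,v\}$ have level $i$, and for these pairs they give the sign of $x_v-x_u$. Now
\[ \chi(u,v,z)=\sign\big((x_v-x_u)(x_z-x_u)(\slp(u,z)-\slp(u,v))\big), \]
so we can compare $\slp(u,v)$ and $\slp(u,z)$ in $P^J$ whenever both pairs have a level.

\emph{Horizontal links.} The signs (T2) tell whether $F_{uv}(\xi_j)=0$. By Lemma~\ref{l:row}, they give the ends $u<v$ and the slot of every horizontal link. By Lemma~\ref{l:pencil}(a), its target is the $z\in S$ that minimizes $\slp(u,z)$ subject to $\slp(u,z)\ge\slp(u,v)$.

\emph{Vertical links.} By Lemmas~\ref{l:column} and~\ref{l:pencil}(b), the levels give the slot $(i,j)$, the upper end $u$ and the set $S$ of every vertical link. By Lemma~\ref{l:pencil}(b), its target $w$ is the label of row $i$ that maximizes $\slp(u,w)$ subject to $\slp(u,w)\le\max_{z\in S}\slp(u,z)$. Its lower end is then the $z\in S$ that minimizes $\slp(u,z)$ subject to $\slp(u,z)\ge\slp(u,w)$.

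We now know the ends and the target of every link. The roots are common to all of $\B$, and they determine which end is the parent. Finally, $J$ is the set of links whose three points are not aligned.
\end{proof}

\section{Tools: Cells and their supports}\label{s:cells}

We now turn to random points. Let $Q\subset\R^2$ be a generic set of $k$ points. The \defn{cells} of $Q$ are the connected components of the complement of the lines spanned by $Q$. We write $\cells(Q)$ for the set of cells, and $C_x(Q)$ for the cell that contains a point $x$. For $k\ge1$ there are at most $k^4$ cells, and any line meets at most $\binom k2+1$ of them. Adding a point to $Q$ creates at most $(k+1)^3$ new cells, since each new cell has an edge on one of the $k$ new lines.

The \defn{support} $D(C)$ of a cell $C$ is the set of points of $Q$ that lie on the lines carrying the edges of $C$. We say that a set of points \defn{spares} $C$ if none of the lines it spans meets $C$. A cell $C$ with support $D$ is also a cell of $D$. It is a cell of a generic set $Q'\supseteq D$ if and only if $Q'$ spares $C$, and then its support in $Q'$ is again $D$.

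\begin{lemma}\label{l:support}
A generic set of $k$ points has $O(k^3+1)$ cells whose support has at most five points.
\end{lemma}
\begin{proof}
There are $O(k^2+1)$ cells that are unbounded or have a point of the set in their closure. Let $C$ be any other cell with $|D(C)|\le5$. Consecutive edges of $C$ lie on lines spanned by disjoint pairs. So three consecutive edges lie on lines that we can name $ab$, $cd$ and $ab'$, with $D(C)=\{a,b,b',c,d\}$. The first and the third pair are not disjoint, so $C$ is not a triangle. The next edge lies on a line other than $cd$ that is spanned by two of $b,c,d$, say $cb$.

Both $cb$ and $cd$ carry an edge of $C$, so they are consecutive among the spanned lines through $c$. Thus $(a,b,c)$ leaves at most two choices for $d$, and then at most four choices for $C$.
\end{proof}

\section{The cell of a given point is easily cut}\label{s:hazard}

From now on $\mu$ is a line-free probability measure, and \emph{all error terms are uniform in $\mu$}. Almost surely, $\Pi_\lambda$ is generic, and a given point $x$ lies on none of the lines it spans.

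Consider the pairs $(C,D)$ where $D$ is a finite generic set and $C$ is a cell of $D$ with support $D$. We define a measure $\omega$ on these pairs by
\[ \int f\,d\omega:=\sum_{j\ge0}\frac1{j!}\int\sum_Cf(C,D)\,d\mu^j(D). \]
Let $E_\lambda=E_\lambda(C,D)$ be the event that $\Pi_\lambda\cup D$ spares $C$. It has probability at least $e^{-\lambda}$. The Mecke formula gives
\begin{equation}\label{eq:mecke}
\E\sum_{C\in\cells(\Pi_\lambda)}f(C,D(C),\Pi_\lambda)=\int\lambda^{|D|}\,\Prob(E_\lambda)\,\E\big[f(C,D,\Pi_\lambda\cup D)\mid E_\lambda\big]\,d\omega.
\end{equation}
Let $\rho_C(a):=\mu\{b\ne a:\text{the line $ab$ meets }C\}$. The \defn{hazard} of $(C,D)$ at intensity $\lambda$ is the number
\[ X(C,D):=\lambda\,\E\Big[\sum_{a\in\Pi_\lambda\cup D}\rho_C(a)\ \Big|\ E_\lambda\Big]. \]
For a cell $C$ of $\Pi_\lambda$ we write $X(C)=X(C,D(C))$. The next three lemmas show that the hazard is asymptotically at most $4$ on average over the cells, and tends to be larger for the cell of a given point.

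\begin{lemma}\label{l:total}
For $\lambda\ge1$ we have $\E\sum_{C\in\cells(\Pi_\lambda)}X(C)\le\lambda^4/2+O(\lambda^3)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:mecke}, the left-hand side equals $\lambda\,\E\sum_{a\in\Pi_\lambda}\sum_{C\in\cells(\Pi_\lambda)}\rho_C(a)$. With $K=|\Pi_\lambda|$, the inner sum is at most $\binom K2+1$, and $\E\big[K\big(\binom K2+1\big)\big]=\lambda^3/2+O(\lambda^2)$.
\end{proof}

\begin{lemma}\label{l:survive}
For every pair $(C,D)$ and every $s\ge0$,
\[ \Prob(E_{(1+s)\lambda})\ge\Prob(E_\lambda)\exp\big(-(s+s^2/2)X(C,D)\big). \]
\end{lemma}
\begin{proof}
We start with a standard correlation bound. For a measurable $U\subseteq\R^2$, let $\phi(\tau)$ be the probability that $\Pi_\tau\cap U$ spares $C$. Differentiating the series that defines $\phi$ shows that $-\phi'(\tau)$ is the integral over $b\in U$ of the probability that $\Pi_\tau\cap U$ spares $C$ while $(\Pi_\tau\cap U)\cup\{b\}$ does not. By a union bound and the Mecke formula,
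\[ -\phi'(\tau)\le\E\Big[\one_{\{\Pi_\tau\cap U\text{ spares }C\}}\sum_{a\in\Pi_\tau\cap U}\rho_C(a)\Big]\le\tau\phi(\tau)\int_U\rho_C\,d\mu. \]
Hence $\phi(\tau)\ge\exp\big(-\frac{\tau^2}2\int_U\rho_C\,d\mu\big)$.

\medskip

Write $\Pi_{(1+s)\lambda}$ as the union of $\Pi_\lambda$ and an independent Poisson process $\Pi'$ of intensity $s\lambda\mu$. Suppose that $E_\lambda$ holds, and let $U$ be the set of points $b$ such that $\Pi_\lambda\cup D\cup\{b\}$ spares $C$. Then $E_{(1+s)\lambda}$ holds if $\Pi'$ has no point outside $U$ and $\Pi'\cap U$ spares $C$. Given $\Pi_\lambda$, these two events are independent. So on $E_\lambda$ we have
\begin{equation}\label{eq:cond}
\Prob(E_{(1+s)\lambda}\mid\Pi_\lambda)\ge\exp\pth{-s\lambda\,\mu(\R^2\setminus U)-\frac{s^2\lambda^2}2\int_U\rho_C\,d\mu}.
\end{equation}
A union bound gives $\mu(\R^2\setminus U)\le\sum_{a\in\Pi_\lambda\cup D}\rho_C(a)$, and so $\lambda\,\E[\mu(\R^2\setminus U)\mid E_\lambda]\le X(C,D)$. The Mecke formula gives
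\[ \lambda\,\E\Big[\one_{E_\lambda}\int_U\rho_C\,d\mu\Big]=\E\Big[\one_{E_\lambda}\sum_{a\in\Pi_\lambda}\rho_C(a)\Big], \]
and so $\lambda^2\,\E[\int_U\rho_C\,d\mu\mid E_\lambda]\le X(C,D)$. We conclude by averaging~\eqref{eq:cond} conditionally on $E_\lambda$ and applying Jensen's inequality.
\end{proof}

\begin{lemma}\label{l:laplace}
Let $x\in\R^2$ and $C_x=C_x(\Pi_\lambda)$. For every $\theta\ge0$,
\[ \E\big[e^{-\theta X(C_x)}\,\one_{\{|D(C_x)|\ge6\}}\big]\le(1+2\theta)^{-3}. \]
\end{lemma}
\begin{proof}
Choose $s\ge0$ with $\theta=s+s^2/2$, so that $(1+s)^2=1+2\theta$. By~\eqref{eq:mecke} and Lemma~\ref{l:survive}, the expectation is
\[ \int_{x\in C,\ |D|\ge6}\lambda^{|D|}\,\Prob(E_\lambda)\,e^{-\theta X(C,D)}\,d\omega\le(1+s)^{-6}\int_{x\in C}\big((1+s)\lambda\big)^{|D|}\,\Prob(E_{(1+s)\lambda})\,d\omega. \]
By~\eqref{eq:mecke} again, the last integral is the expected number of cells of $\Pi_{(1+s)\lambda}$ that contain $x$, which is $1$.
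\end{proof}

\section{Independent points reach few chirotopes}\label{s:typical}

Put $M=\log n$ and $\beta=M^2/n^4$. For a finite generic set $Q$, define
\[ G(Q):=\int\log\pth{1+\frac\beta{\mu(C_x(Q))}}d\mu(x)=\sum_{C\in\cells(Q)}\mu(C)\log\pth{1+\frac\beta{\mu(C)}}, \]
where cells of measure zero contribute nothing. Then $G(Q)+\log\frac1\beta$ is an upper bound on the entropy of the partition into cells, and it is insensitive to any single point of $Q$. Indeed, cells shrink when a point is added, and each term of the sum lies in $[0,\beta]$. So $G$ is nondecreasing, and for generic $Q\cup\{p\}$ of size at most $n$,
\begin{equation}\label{eq:lip}
0\le G(Q\cup\{p\})-G(Q)\le\beta n^3=M^2/n.
\end{equation}

\begin{lemma}\label{l:mean}
If $Q$ consists of $n-1$ independent points of law $\mu$, then $\E\,G(Q)\le\log(\kappa M^2)+o(1)$.
\end{lemma}
\begin{proof}
Let $\lambda=n+n^{2/3}$. Then $\Prob(|\Pi_\lambda|\ge n)=1-O(n^{-1/3})$. Since $G$ is nonnegative and nondecreasing, it suffices to prove the bound for $\E\,G(\Pi_\lambda)$.

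Give each cell $C$ of $\Pi_\lambda$ the weight $W(C)=\min(X(C),M)$ if $|D(C)|\ge6$, and $W(C)=M$ otherwise. Let $x$ be an independent point of law $\mu$, and write $C_x=C_x(\Pi_\lambda)$ and $W=W(C_x)$. By Lemmas~\ref{l:support} and~\ref{l:total},
\[ \E\Big[W\cdot\Big(1+\frac\beta{\mu(C_x)}\Big)\Big]\le M+\beta\,\E\sum_CW(C)\le M+\beta\pth{\frac{\lambda^4}2+O(M\lambda^3)}=\pth{\frac12+o(1)}M^2. \]
By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\E\,G(\Pi_\lambda)+\E\log W\le\log(M^2/2)+o(1).
\end{equation}

Lemma~\ref{l:laplace} gives $\E e^{-\theta W}\le(1+2\theta)^{-3}+e^{-M\theta}$. We also have $\E e^{-\theta W}\le1\le(1+2\theta)^{-3}+6\theta$. Taking the geometric mean of the two error terms,
\[ \E e^{-\theta W}\le(1+2\theta)^{-3}+\sqrt{6\theta}\,e^{-M\theta/2}. \]
Now $(1+2\theta)^{-3}=\E e^{-2\theta Z}$, where $Z$ has density $z^2e^{-z}/2$ on $(0,\infty)$, and $\E\log Z=\Gamma'(3)/\Gamma(3)=\frac32-\gamma$. We apply the identity $\log y=\int_0^\infty(e^{-\theta}-e^{-\theta y})\frac{d\theta}\theta$ to $W$ and to $2Z$. (For $W$, the bound $W\le M$ justifies exchanging expectation and integral.) This yields
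\[ \E\log W\ge\E\log(2Z)-\int_0^\infty\sqrt{6/\theta}\;e^{-M\theta/2}\,d\theta=\log2+\frac32-\gamma-O(M^{-1/2}). \]
With~\eqref{eq:jensen} and $\kappa=\frac14e^{\gamma-3/2}$, this is the claim.
\end{proof}

Let $P=(p_1,\dots,p_n)$ have law $\mu^n$. Let $C_v$ be the cell of $P\setminus\{p_v\}$ that contains $p_v$, and put
\[ Y_v:=\log\pth{1+\frac\beta{\mu(C_v)}},\qquad Y:=\frac1n\sum_{v=1}^nY_v. \]
Lemma~\ref{l:mean} says that $\E Y\le\log(\kappa M^2)+o(1)$.

\begin{lemma}\label{l:var}
We have $\Var Y=o(1)$.
\end{lemma}
\begin{proof}
There are at most $n^4$ cells, so $\E e^{Y_1}\le1+M^2$. Hence $\E Y_1^2$ and $\E Y_1^3$ are $O(M^2)$. By symmetry, it suffices to show that $\Cov(Y_1,Y_2)=o(1)$.

Let $Q=\{p_3,\dots,p_n\}$, and for $v=1,2$ define $Y'_v$ like $Y_v$, with $C_{p_v}(Q)$ in place of $C_v$. Then $0\le Y'_v\le Y_v$, and $\E(Y_v-Y'_v)\le M^2/n$ by~\eqref{eq:lip}. By the Cauchy--Schwarz inequality,
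\[ \E(Y_v-Y'_v)^2\le\big(\E(Y_v-Y'_v)\big)^{1/2}\big(\E Y_v^3\big)^{1/2}=O(M^2n^{-1/2}). \]
So $\Cov(Y_1,Y_2)=\Cov(Y'_1,Y'_2)+O(M^2n^{-1/4})$. Given $Q$, the variables $Y'_1$ and $Y'_2$ are independent with mean $G(Q)$. Thus $\Cov(Y'_1,Y'_2)=\Var G(Q)$, which is at most $M^4/n$ by~\eqref{eq:lip} and the Efron--Stein inequality.
\end{proof}

\begin{proposition}\label{p:typical}
There is a sequence $\varepsilon_n\to0$ with the following property. For every line-free $\mu$ there is a set $\mathcal A$ of generic chirotopes of size $n$, closed under relabeling, such that
\[ |\mathcal A|\le\big(e^{\varepsilon_n}\kappa n^4\big)^n\qquad\text{and}\qquad\Prob(\chi_P\in\mathcal A)\ge1-\varepsilon_n. \]
\end{proposition}
\begin{proof}
Let $\pi(\chi)=\Prob(\chi_P=\chi)$. For a chirotope $\chi$ with $\pi(\chi)>0$, which is necessarily generic, apply~\eqref{eq:tensor} to the set $A$ of its realizations. For $P\in A$, the set $A_v(P)$ is exactly the cell $C_v$, and $\log\frac1{\mu(C_v)}\le\log\frac1\beta+Y_v$. So, almost surely,
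\[ \frac1n\log\frac1{\pi(\chi_P)}\le\log\frac1\beta+\E[Y\mid\chi_P]. \]
The right-hand side has mean at most $\log(\kappa n^4)+o(1)$ by Lemma~\ref{l:mean}, and variance at most $\Var Y=o(1)$ by Lemma~\ref{l:var}. By Chebyshev's inequality there is a sequence $\varepsilon_n\to0$, independent of $\mu$, such that $\chi_P$ belongs to
\[ \mathcal A:=\big\{\chi:\pi(\chi)\ge(e^{\varepsilon_n}\kappa n^4)^{-n}\big\} \]
with probability at least $1-\varepsilon_n$. The bound on $|\mathcal A|$ holds because the probabilities sum to $1$, and $\mathcal A$ is closed under relabeling because $\pi$ is invariant.
\end{proof}

\section{Proof of Theorems~\ref{t:count}, \ref{t:conc} and~\ref{t:all}}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:count}]
The upper bound is in Proposition~\ref{p:upper}. For the lower bound, let $m=n-12\lceil n^{2/3}\rceil$ and let $\B$ be the family given by Lemma~\ref{l:many}. We have $n\ge m+12R$ and $m^{4m}=n^{4n}e^{-o(n)}$. By Proposition~\ref{p:decode},
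\[ g_n\ge|\B|\ge(2/e^3)^nn^{4n}e^{-o(n)}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:conc}]
Let $\mathcal A$ be the set given by Proposition~\ref{p:typical}. By Theorem~\ref{t:count},
\[ \pth{\frac{|\mathcal A|}{g_n}}^{1/n}\le\frac{\kappa e^3}2+o(1)=\exp\pth{\gamma+\frac32-3\log2}+o(1). \]
We have $\gamma+\frac32<2.07722$ and $3\log2>2.07944$, so the constant on the right is less than $0.9978$. This proves the statement for chirotopes.

By Lemma~\ref{l:sym}, the chirotopes in $\mathcal A$ represent at most $|\mathcal A|/(n-1)!$ order types, while there are at least $g_n/n!$ generic order types. The proportion is thus at most $n|\mathcal A|/g_n$, which is also below $0.998^n$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:all}]
The upper bound is in Proposition~\ref{p:upper}. The blueprints used for Theorem~\ref{t:count} have $2n-o(n)$ links, so Proposition~\ref{p:decode} gives $a_n\ge(8/e^3)^nn^{4n}e^{-o(n)}$. With the upper bound of Theorem~\ref{t:count}, we get
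\[ g_n/a_n\le\big(e^3/64+o(1)\big)^n, \]
and $e^3/64<0.314$. There are at most $g_n/(n-1)!$ generic order types by Lemma~\ref{l:sym}, and at least $a_n/n!$ order types in all. So the proportion for order types is at most $ng_n/a_n$, which is below $0.32^n$ for large $n$.
\end{proof}

\end{document}
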